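\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\ct}{\mathbin{\lrcorner}}

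\begin{document}
\title[Autoequivalences, symplectic orbifolds, and weak splitting]{Autoequivalences, symplectic orbifolds, and the weak splitting property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Beauville's weak splitting property for singular symplectic varieties. We prove that it holds on a whole deformation class of irreducible symplectic orbifolds with $b_2\geq 6$, as soon as one member of Picard number at least $3$ has a derived autoequivalence of nonzero rank.

As a consequence, the subring of the Chow ring generated by divisors injects into cohomology for every projective orbifold of Nikulin type. The same holds for all projective deformations of the terminalizations of quotients of Hilbert schemes of $K3$ surfaces and of generalized Kummer varieties by abelian groups of induced symplectic automorphisms.

The proof deforms Fourier--Mukai kernels in a twisted, nonalgebraic direction. This produces an action of an arithmetic group on a part of the Grothendieck group.
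\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The weak splitting property}
The subject of this paper is the intersection theory of divisors on singular holomorphic symplectic varieties.

An \emph{irreducible symplectic orbifold} is a compact K\"ahler space $Y$ with quotient singularities in codimension at least $4$, such that $Y_{\mathrm{reg}}$ is simply connected and $H^0(Y_{\mathrm{reg}},\Omega^2)$ is spanned by a symplectic form $\sigma$. A projective variety with quotient singularities has a Chow ring $\CH^*(Y)$ with rational coefficients. It has the \emph{weak splitting property} if the subring generated by divisors injects into cohomology.

Beauville \cite{B} conjectured this property for all nonsingular projective irreducible symplectic varieties, as an extension of his theorem with Voisin on $K3$ surfaces \cite{BV}. It is known for Fano varieties of lines \cite{V}, generalized Kummer varieties \cite{Fu}, and Hilbert schemes of $K3$ surfaces \cite{MN,Ob}. Rie{\ss} \cite{R} proved it in the presence of a Lagrangian fibration. Beauville's splitting principle is studied for global quotient orbifolds in \cite{FTV}, and the conjecture has an evident singular version.

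\begin{question}\label{q}
Does every projective irreducible symplectic orbifold have the weak splitting property?
\end{question}

The property passes to finite quotients. The difficulty lies with the orbifolds obtained by partially resolving a quotient and then deforming it, so that the exceptional divisors and the covering variety disappear. The basic example is the class of fourfolds of \emph{Nikulin type} \cite{CGKK}. They have $b_2=16$, and they are the deformations of the terminalization of $S^{[2]}/\iota$, where $\iota$ is a symplectic involution of a $K3$ surface $S$.

\subsection{Terminalizations of quotients}
Let $X$ be the Hilbert scheme $S^{[n]}$ of a projective $K3$ surface or the generalized Kummer variety $K_n(A)$ of an abelian surface, with $n\geq2$. Let $G$ be a finite abelian group of symplectic automorphisms of the surface which acts on $X$; translations by $A[n+1]$ are allowed. The quotient $X/G$ has a natural $\BQ$-factorial terminalization $Y_0$, recalled in Section~\ref{secquot}.

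\begin{thm}\label{main}
Every projective locally trivial deformation of $Y_0$ has the weak splitting property. In particular, so does every projective orbifold of Nikulin type.
\end{thm}

There is no assumption on the Picard lattice. Further examples are the deformations of the fourfold with $b_2=8$ obtained from $K_2(A)/\pm1$ in \cite{KM}, and of the sixfolds obtained from $K_3(A)/(\BZ/2)^k$ in \cite{BGMM}. The group $G$ may be trivial.

\subsection{Autoequivalences}
Let $\CY$ be the smooth Deligne--Mumford stack canonically attached to $Y$. The \emph{rank} of an autoequivalence of $D^b(\CY)$ is the generic rank of its kernel. Theorem \ref{main} is deduced from the following criterion.

\begin{thm}\label{crit}
Consider a deformation class of irreducible symplectic orbifolds with $b_2\geq6$. Assume that one projective member has Picard number at least $3$ and an autoequivalence of nonzero rank. Then every projective member has the weak splitting property.
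\end{thm}

We do not know whether every deformation class satisfies this assumption, so Question \ref{q} is not answered in full. Our method also does not apply to singularities which are not quotient singularities.

\subsection{Zero-cycles and the strategy}
Following Taelman \cite{T}, autoequivalences act on the subalgebra $\SH\subset H^*(Y,\BQ)$ generated by $H^2$; see Proposition~\ref{hh}. Let $T$ be the kernel of this action. The main geometric input is the following.

\begin{thm}\label{zero}
Let $Y$ be a projective irreducible symplectic orbifold. There is a nonempty finite set $Z\subset Y_{\mathrm{reg}}$ such that $[\CO_Z]\in K_0(\CY)_\BQ$ is fixed by $T$.
\end{thm}

For $K3$ surfaces, a stronger result is due to Huybrechts \cite{H}. It rests on the deformation of kernels to nonalgebraic surfaces in \cite{HMS}. We borrow that idea, and add a gerbe to the deformation in order to eliminate vector bundles.

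By Theorem \ref{zero}, a nontrivial part of $K_0(\CY)$ carries an action of the image of the autoequivalence group in $\mathrm{GL}(\SH)$. We show that this image is often an arithmetic group of real rank $2$, and we extract the required relations from its representation theory. That a Lie algebra action on cycles explains the weak splitting property was observed by Oberdieck \cite{Ob}. The transport of equivalences through moduli by deforming their kernels appears in \cite{AT,Ma}.

\subsection{Conventions}
We work over $\BC$, and Chow groups have rational coefficients. Autoequivalences are of Fourier--Mukai type. Sheaves, forms, and metrics live on the stack $\CY$. The Chern character takes values in $\CH^*(Y)$ or $H^*(Y,\BQ)$, with no twisted sectors, and $v=\ch\cdot\sqrt{\mathrm{td}}$. We write $\dim Y=2n$. Subscripts $1,2$ denote pull-backs from the factors of $Y\times Y$.

\section{Autoequivalences of symplectic orbifolds}

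In this section $Y$ is a projective irreducible symplectic orbifold. We collect the facts on periods and Hochschild cohomology which are used later.

\subsection{Periods}\label{secper}
Deformations of $Y$ are unobstructed and locally trivial. The space $H^2(Y,\BQ)$ carries the Beauville--Bogomolov form $q=(\ ,\ )$ of signature $(3,b_2-3)$. The Fujiki relation and the local Torelli theorem hold, and every K\"ahler class contains a hyperk\"ahler metric; see \cite{Me}. For $b_2\geq6$ we use two global results.
\begin{enumerate}
\item[(P1)] The monodromy group $\Mon$ has finite index in the orthogonal group of $H^2(Y,\BZ)/\mathrm{torsion}$. A parallel transport operator on $H^2$ which preserves Hodge structures and maps an ample class to an ample class is induced by an isomorphism \cite{Me,BL}.
\item[(P2)] There is a constant $C$, depending only on the deformation class, such that the ample cone is cut out in the positive cone by hyperplanes $z^\perp$ with $z\in\NS(Y)$ and $-C\leq q(z)<0$. See \cite{LMP}, which extends \cite{AV}.
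\end{enumerate}
We call an integral class $z$ \emph{short} if $-C\leq q(z)<0$. The hyperplanes orthogonal to short classes of $\NS(Y)$ are locally finite in the positive cone.

Let $W\subset\NS(Y)_\BQ$ be a subspace containing an ample class. By a \emph{$W$-family} through $Y$ we mean a projective family over a nonsingular connected variety, on which $W$ is spanned by line bundles, and which is locally complete among the deformations keeping $W$ of type $(1,1)$. Such families exist by Artin's algebraization theorem.

\subsection{The Looijenga--Lunts--Verbitsky algebra}
Put
\[
\widetilde H=\BQ\beta^*\oplus H^2(Y,\BQ)\oplus\BQ\beta,
\]
where $\beta,\beta^*$ are isotropic, of type $(1,1)$, orthogonal to $H^2$, and $(\beta,\beta^*)=-1$. The Lefschetz operators $e_\lambda$ and their duals generate a Lie algebra $\Fg\simeq\so(\widetilde H)$, in which
\[
e_\lambda(\beta^*)=\lambda,\qquad e_\lambda(\mu)=(\lambda,\mu)\beta,\qquad e_\lambda(\beta)=0.
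\]
The subalgebra $\so(H^2)$ acts by derivations and kills the Chern classes. After extension of scalars it contains the Weil operators of all deformations of $Y$. The $\Fg$-module $\SH$ is the harmonic part of $\mathrm{Sym}^n\widetilde H$, and $\beta^n$ is a multiple of the point class. These results of \cite{LL,Ve} follow from pointwise identities for hyperk\"ahler metrics, Hodge theory, and the local Torelli theorem. Their proofs are the same for orbifolds.

Contraction embeds
\[
\mathrm{HT}^2=H^2(\CO_\CY)\oplus H^1(T_\CY)\oplus H^0(\wedge^2T_\CY)
\]
in $\Fg_\BC=\wedge^2\widetilde H_\BC$ as the subspace $\bar\sigma\wedge\widetilde H^{1,1}$; see \cite{T}. Here $H^2(\CO_\CY)$ corresponds to $\bar\sigma\wedge\beta$, and $H^1(T_\CY)$ to $\bar\sigma\wedge H^{1,1}(Y)$.

\subsection{Hochschild cohomology}
A perfect complex $P$ on a smooth proper Deligne--Mumford stack $M$ is called \emph{semiregular} if the map
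\[
\Ext^2(P,P)\to\bigoplus_pH^{p+2}(M,\Omega^p_M),\qquad o\mapsto\big(\mathrm{tr}(o\cdot\At(P)^p)\big)_p
\]
of \cite{BF} is injective.

Let $\Phi$ be an autoequivalence of $D^b(\CY)$ with kernel $P$. We write $\Phi^H$ for the endomorphism of $H^*(Y,\BQ)$ defined by the correspondence $v(P)$. Since the twisted sectors are omitted, $\Phi^H$ need not be compatible with composition. The next proposition shows that they can nevertheless be ignored for our purposes. Part (a) is Taelman's theorem \cite{T} when $Y$ is nonsingular, and we follow his proof.

\begin{prop}\label{hh}\leavevmode
\begin{enumerate}
\item[(a)] The operator $\Phi^H$ preserves $\SH$, and $\tau(\Phi)=\Phi^H|_{\SH}$ defines a representation which preserves the Mukai pairing. The orthogonal projection $\bar v:K_0(\CY)\to\SH$ of $v$ is equivariant. Moreover, $\tau(\Phi)$ normalizes $\Fg$ and acts on it through a Hodge similitude of $\widetilde H$.
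\item[(b)] If $\tau(\Phi)$ commutes with $u\in\mathrm{HT}^2$, then $\Phi^H$ commutes with $u$ on all of $H^*(Y,\BC)$.
\item[(c)] The kernel $P$ is semiregular on $\CY\times\CY$.
\end{enumerate}
\end{prop}

\begin{proof}
The groups $\HH^*(\CY)$ and $\HH_*(\CY)$ are direct sums indexed by the components of the inertia stack. By the local computation in \cite{ACH}, a component of codimension $c$ contributes to $\HH^i$ only for $c\leq i\leq4n-c$, and to $\HH_i$ only for $|i|\leq2n-c$. The twisted components have $c\geq4$. Hence $\HH^2$, $\HH^{4n-2}$, and $\HH_{2n}$ are untwisted.

The untwisted part of $\HH^*$ is a subalgebra, and its action preserves each summand of $\HH_*$. The Hochschild--Kostant--Rosenberg (HKR) isomorphism, modified by $\sqrt{\mathrm{td}}$, identifies the untwisted parts with $H^*(\wedge^*T_\CY)$ and $H^*(Y,\BC)$, and identifies the action with contraction. This is proven in \cite{CRV} on arbitrary ringed sites, so it applies to the \'etale site of $\CY$. In particular $\HH^2=\mathrm{HT}^2$.

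The equivalence $\Phi$ acts on the algebra $\HH^*$ and on the module $\HH_*$, compatibly with Chern characters and the Mukai pairing. By the Riemann--Roch theorem \cite{CKS}, the untwisted summand of $\HH_*$ is orthogonal to the others, and the corresponding diagonal block of $\Phi$ is $\Phi^H$.

Now $\SH_\BC$ is generated from $\HH_{2n}=\BC\sigma^n$ by the action of $\HH^2$. It is therefore preserved by $\Phi$, and so is its orthogonal complement. The rational operator $\tau(\Phi)$ normalizes $\mathrm{HT}^2$ and its complex conjugate, which together generate $\Fg_\BC$. An automorphism of $\so(\widetilde H)$ which preserves the representation $\SH$ comes from a similitude \cite{T}. This proves (a).

Since $\HH^2$ acts faithfully on $\SH_\BC$, the assumption in (b) says that $\Phi$ fixes $u\in\HH^2$. So $\Phi$ commutes with $u$ on $\HH_*$, and we take the untwisted block.

The canonical bundle of $\CY\times\CY$ is trivial. The Serre dual of the semiregularity map is thus
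\[
\bigoplus_{p+q=4n-2}H^q(\wedge^pT_{\CY\times\CY})\to\Ext^{4n-2}(P,P),\qquad u\mapsto u\ct\At(P)^p.
\]
Restrict it to classes pulled back from the second factor. The HKR isomorphism is given by the exponential of the universal Atiyah class \cite{C}. Hence, up to nonzero constants on the summands, we obtain the natural map
\[
\HH^{4n-2}(\CY)\to\Ext^{4n-2}(P,P)
\]
given by convolution with $P$; compare \cite{To}. It is bijective since $\Phi$ is an equivalence. This proves (c).
\end{proof}

\section{Twisted deformations and zero-cycles}

In this section we prove Theorem \ref{zero}.

\subsection{Deforming a semiregular complex}
Let $M$ be a smooth Deligne--Mumford stack with projective coarse space and trivial generic stabilizer. Every perfect complex on $M$ is represented by a bounded complex of vector bundles, and GAGA holds. Let $(M_t)$ be a holomorphic deformation of $M$ over a disc, and let $b\in H^2(M,\BC)$.

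The formal completion of the family at $t=0$ is a sheaf of rings $\CO_t$ on the analytic site of $M$. It is locally isomorphic to $\CO_M[[t]]$, which is a Noetherian sheaf of rings \cite{KS}. The class $\exp(tb)\in H^2(M,1+t\BC[[t]])$ defines a gerbe which is trivial modulo $t$.

The following is a twisted form of the semiregularity theorem of Buchweitz--Flenner and Pridham \cite{BF,P}. We include a Chern--Weil proof in the spirit of \cite{BLM}.

\begin{lem}\label{deform}
Let $P$ be semiregular. Assume that $\ch(P)$ is a Hodge class on every $M_t$ and that $b\cdot\ch(P)=0$. Then $P$ extends to an $\exp(tb)$-twisted perfect complex of $\CO_t$-modules.
\end{lem}

\begin{proof}
Let $A$ be the algebra of smooth complex forms on $M$. Trivialize the family smoothly, so that the complex structure is given by a Beltrami differential depending holomorphically on $t$. The $(1,0)$-forms of $M_t$ generate a differential ideal $I\subset A[[t]]$, and each $A[[t]]/I^p$ is $t$-torsion-free. By Hodge theory, the cohomology of $A[[t]]/(I^p,t^{k+1})$ is the reduction modulo $t^{k+1}$ of the bundle with fibers $H^*(M_t,\BC)/F^p$. In particular it is free over $\BC[t]/t^{k+1}$.

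Represent $b$ by a closed form, and $P$ by a complex of vector bundles $(V,\delta)$. Let $\nabla$ be a connection on the graded bundle $V$ with $(0,1)$-part $\bar\partial$. We construct a superconnection $\BA$ on $A(V)[[t]]$ of total degree $1$, equal to $\nabla+\delta$ modulo $t$, such that
\begin{equation}\label{curv}
R:=\BA^2-tb\equiv0\pmod I.
\end{equation}
This holds modulo $t$, and $R_0=(\nabla+\delta)^2$ represents the Atiyah class modulo $(I^2,t)$.

Suppose that $R\equiv t^ko$ modulo $(I,t^{k+1})$, with $k\geq1$ and $o\in A^{0,*}(\mathrm{End}\,V)$. The Bianchi identity $[\BA,R]=0$ shows that $o$ defines a class in $\Ext^2(P,P)$. We have
\begin{equation}\label{trace}
\Str(R^{p+1})\equiv(p+1)\,t^k\,\Str(oR_0^p)\pmod{I^{p+1},\,t^{k+1}}.
\end{equation}
On the other hand, $\Str(e^R)=e^{-tb}\,\Str(e^{\BA^2})$, and the de Rham class of $\Str(e^{\BA^2})$ does not depend on the superconnection. As $b\cdot\ch(P)=0$, the class of $\Str(R^{p+1})$ is a constant multiple of $\ch_{p+1}(P)$. It lies in $F^{p+1}$ for all $t$. So the left-hand side of \eqref{trace} is exact in $A[[t]]/(I^{p+1},t^{k+1})$.

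By the freeness noted above, $\Str(oR_0^p)$ vanishes in $H^{2p+2}(M,\BC)/F^{p+1}$, and hence in the subspace $H^{p+2}(\Omega^p_M)$. Semiregularity gives $o=[\bar\partial+\delta,a]$ for some $a$. Replacing $\BA$ by $\BA-t^ka$ solves \eqref{curv} to the next order. We obtain $\BA$ in the limit.

On a small Stein chart, write $b=d\eta$. Then $\BA-t\eta$ is an $\CO_t$-linear differential on the sheaf $A(V)[[t]]/I$. Modulo $t$, this is the Dolbeault resolution of $P$. By the Dolbeault lemma and homological perturbation, it is locally quasi-isomorphic to a bounded complex of free $\CO_t$-modules of finite rank. Two choices of $\eta$ differ locally by $df$, and multiplication by $e^{tf}$ identifies the two complexes. These identifications satisfy the cocycle condition up to the exponential of $t$ times a \v Cech cocycle representing $b$, for the appropriate sign convention.
\end{proof}

Let $\kappa\in H^1(T_M)$ be the Kodaira--Spencer class of the family.

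\begin{lem}\label{sheaves}
In the situation of Lemma \ref{deform}, the class $[P]\in K_0(M)$ is an integral combination of classes of coherent sheaves $F$ satisfying
\begin{equation}\label{obs}
\kappa\ct\ch(F)+c\,b^{0,2}\cdot\ch(F)=0.
\end{equation}
Here $c\neq0$ is a universal constant.
\end{lem}

\begin{proof}
Let $\mathcal H^i$ be the cohomology sheaves of the deformation of $P$. They are coherent twisted $\CO_t$-modules, and
\[
[P]=\sum_i(-1)^i\big([\mathcal H^i/t\mathcal H^i]-[\mathrm{Ker}(t|\mathcal H^i)]\big).
\]
The expression in parentheses is additive in $\mathcal H^i$ and vanishes on sheaves killed by $t$. The $t$-torsion of $\mathcal H^i$ is coherent, and is killed by a power of $t$ since $M$ is compact. We may therefore replace $\mathcal H^i$ by its torsion-free quotient $\CG$. It remains to prove \eqref{obs} for $F=\CG/t\CG$.

The sheaf $\CG/t^2\CG$ is a flat twisted first-order deformation of $F$. This forces
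\begin{equation}\label{obs2}
\kappa\ct\At(F)\pm b^{0,2}\cdot\mathrm{id}=0\in\Ext^2(F,F);
\end{equation}
compare \cite{To}. Indeed, take a finite locally free resolution of $F$, with holomorphic connections $\nabla_i$ on small charts. Let $\kappa_{ij}$ represent $\kappa$. On each chart, the resolution lifts to a resolution of $\CG/t^2\CG$ with differential $\delta+ta_i$. The gluing maps lift to chain maps $1+t(\nabla_{j,\kappa_{ij}}+u_{ij})$, where $u_{ij}$ is $\CO$-linear. They satisfy the twisted cocycle condition up to homotopies $th_{ijk}$. The Atiyah class is represented by $([\nabla_i,\delta],\nabla_i-\nabla_j)$, and the relations just listed say that the coboundary of $(a_i,u_{ij},h_{ijk})$ represents the left-hand side of \eqref{obs2}.

Multiplying \eqref{obs2} by $\At(F)^p$ and taking traces gives \eqref{obs}.
\end{proof}

\subsection{Supports}
Fix a hyperk\"ahler metric on $Y$ with K\"ahler form $\omega$. Its group $H$ of holomorphic isometries is finite, since $Y$ has no holomorphic vector fields.

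\begin{lem}\label{support}
Let $Z$ be a nonzero effective cycle of pure dimension $d$ on $Y\times Y$ such that
\[
(\sigma_2-\sigma_1)\cdot[Z]=(\omega_2-\omega_1)\cdot[Z]=0
\]
in cohomology. Then $d\leq2n$. If $d=2n$, every component of $Z$ is the graph of an element of $H$.
\end{lem}

\begin{proof}
We may assume $d\geq2$. We have
\[
\int_Z(\sigma_2-\sigma_1)\wedge(\bar\sigma_2-\bar\sigma_1)\wedge(\omega_1+\omega_2)^{d-2}=0.
\]
The integrand is a positive multiple of the squared norm of $(\sigma_2-\sigma_1)|_Z$. Hence $Z$ is isotropic for the symplectic form $\sigma_2-\sigma_1$, and $d\leq2n$.

Let $d=2n$. The form $\omega^{2n}$ is a constant multiple of $(\sigma\bar\sigma)^n$, so $\omega_1^{2n}=\omega_2^{2n}$ pointwise on $Z$. Minkowski's determinant inequality gives
\[
(\omega_1+\omega_2)^{2n}\geq2^{2n}\omega_1^{2n}
\]
on $Z$, with equality only where $\omega_1=\omega_2$. By assumption the two sides have the same integral. Thus $\omega_1=\omega_2$ on every component $Z'$ of $Z$. It follows that both projections of $Z'$ are finite, and that $Z'$ is the graph of a local holomorphic isometry near its general point.

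Consider a local branch of $Z'$ at a point of $Y_{\mathrm{reg}}\times Y_{\mathrm{reg}}$. The local isometries at nearby general points of the branch extend, through the exponential maps, to balls of a fixed radius. The metric is real analytic, so the branch is the graph of such an extension. Hence the normalization of $Z'$ is \'etale in codimension $1$ over each factor. As $Y_{\mathrm{reg}}$ is simply connected, both projections are isomorphisms.
\end{proof}

\subsection{Proof of Theorem \ref{zero}}
Let $\Phi\in T$, with kernel $P$ on $M=\CY\times\CY$. By Proposition \ref{hh} (b), the rational operator $\Phi^H$ commutes with $\mathrm{HT}^2$ and its conjugate, hence with $\Fg$. So $\ch(P)$ is invariant under the diagonal action of $\so(H^2)$, and is killed by $\theta=\bar\sigma_2-\bar\sigma_1$. In particular, it is a Hodge class on $Y_t\times Y_t$ for every deformation $Y_t$ of $Y$.

Choose a deformation whose Kodaira--Spencer class $\xi$ satisfies $\xi\ct\sigma=\omega$, and put $\kappa=\xi_1+\xi_2$. For a rational class $w$ on $M$, the equation
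\[
\kappa\ct w+cs\,\theta\cdot w=0
\]
holds either for all $s\in\BC$ or for at most one. Choose $s$ outside the countably many exceptional values. Proposition \ref{hh} (c) allows us to apply Lemma \ref{sheaves} with $b=s\theta$. It expresses $[P]$ through coherent sheaves $F$ with
\[
\kappa\ct\ch(F)=\theta\cdot\ch(F)=0.
\]

The lowest term of $\ch(F)$ is the class of the top-dimensional part $Z_F$ of the support cycle. Conjugating the second equation gives $(\sigma_2-\sigma_1)[Z_F]=0$. Applying the derivation $\kappa\ct$ then gives $(\omega_2-\omega_1)[Z_F]=0$. By Lemma \ref{support}, the components of the support of $F$ which dominate the first factor are graphs of elements of $H$.

Hence there are integers $m_g$ such that
\[
\Phi[\CO_y]=\sum_{g\in H}m_g[\CO_{g(y)}]\in K_0(\CY)_\BQ
\]
for general $y$. Moving $y$ on a complete curve in $Y_{\mathrm{reg}}$ extends this to all $y\in Y_{\mathrm{reg}}$. Since $\tau(\Phi)$ fixes the point class, we have $\sum m_g=1$. So any $H$-orbit $Z\subset Y_{\mathrm{reg}}$ has the required property. \qed

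\section{Arithmetic groups}

For a subspace $W\subset\NS(Y)_\BQ$ containing an ample class, let
\[
G_W=\mathrm{SO}(\BQ\beta^*\oplus W\oplus\BQ\beta)\subset\mathrm{SO}(\widetilde H).
\]
This group acts faithfully on $\SH$. We say that $Y$ is \emph{$W$-large} if the image of $\tau$ contains an arithmetic subgroup of $G_W$.

An autoequivalence $\Phi$ sends the line $\BQ\beta^n$ to a line $\BQ\beta'^n$, where $\beta'$ is rational, isotropic, and of type $(1,1)$. Its rank is nonzero if and only if $(\beta,\beta')\neq0$. In particular, a $W$-large orbifold has an autoequivalence of nonzero rank.

\subsection{Constructing autoequivalences}

\begin{prop}\label{large}
Assume that $Y$ has Picard number at least $3$ and an autoequivalence $\Phi$ of nonzero rank. Let $W\subset\NS(Y)_\BQ$ contain an ample class. Then the general fiber of a $W$-family through $Y$ is $W$-large.
\end{prop}

\begin{proof}
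Put $N=\NS(Y)_\BQ$. The group $G_N$ is absolutely almost simple of real rank $2$. Tensoring with line bundles on $Y$ gives a lattice in the unipotent radical of the stabilizer of $\BQ\beta$. Conjugating by $\Phi$ gives a lattice in the unipotent radical of the stabilizer of $\BQ\beta'$. These two radicals are opposite, so the two lattices generate a Zariski dense subgroup $\Gamma\subset G_N(\BQ)$.

The group $\Gamma$ preserves the finitely generated group $\bar v(K_0(\CY))$, on whose span $G_N$ acts with finite kernel. So $\Gamma$ is contained in an arithmetic subgroup. A discrete Zariski dense subgroup of a simple group of real rank at least $2$ which contains a lattice of a nontrivial horospherical subgroup is itself a lattice \cite{BM}. Hence $\Gamma$ is arithmetic, and so is $\Gamma\cap G_W$.

The group $\Gamma\cap G_W$ is finitely generated. Let $\Psi$ be an autoequivalence inducing one of its generators, with kernel $P$. By Proposition \ref{hh} (b), the operator $\Psi^H$ commutes with $\bar\sigma\wedge(W^\perp\cap H^{1,1})$ and its conjugate. It also commutes with the Weil operator, and hence with $\so(W^\perp)$. So $\ch(P)$ remains a Hodge class on the self-products of the fibers of the $W$-family.

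Choose a Zariski dense holomorphic arc through $[Y]$ in the base. By Lemma \ref{deform} with $b=0$ and by GAGA, the kernel $P$ deforms along it to all orders. Perfect complexes on the self-products of the fibers form a locally geometric stack, locally of finite presentation over the base \cite{TV}. The formal deformation lifts to a smooth chart of finite type. Thus some irreducible component of this chart through $[P]$ dominates the base.

Being the kernel of an equivalence is an open condition, and the Chern character is locally constant. Monodromy fixes $W$, and so commutes with $G_W$ on $\SH$. The chosen generator is therefore induced by an autoequivalence of the general fiber.
\end{proof}

\subsection{Isotropic divisor classes}

\begin{prop}\label{relation}
Let $\Lambda\subset\NS(Y)_\BQ$ be a plane containing an ample class, and assume that $Y$ is $\Lambda$-large. Then $\alpha^{n+1}=0$ in $\CH^*(Y)_\BC$ for every isotropic $\alpha\in\Lambda_\BC$.
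\end{prop}

\begin{proof}
Let $\alpha,\alpha'$ be a basis of $\Lambda_\BC$ consisting of isotropic vectors. Let $\Gamma\subset G_\Lambda$ be an arithmetic subgroup contained in the image of $\tau$. Since $T$ is normal, all autoequivalences preserve the space of invariants
\[
K=(K_0(\CY)_\BC)^T,
\]
and $\Gamma$ acts on $K$. Applying an autoequivalence of nonzero rank to the class in Theorem \ref{zero}, we see that $K$ contains an element of nonzero rank.

For a line bundle $L$ on $Y$ with class $\lambda\in\Lambda$, let $\ell_\lambda$ be multiplication by $\log[L]$ on $K$. We extend $\lambda\mapsto\ell_\lambda$ linearly to $\Lambda_\BC$. These operators commute and lower the dimension of supports, so any product of $2n+1$ of them is zero. Moreover $\ch(\ell_\lambda w)=\lambda\cdot\ch(w)$. If $w$ has nonzero rank, then $\ch(w)$ is a unit in $\CH^*(Y)_\BC$. It therefore suffices to find $w\in K$ with
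\begin{equation}\label{goal}
\mathrm{rk}(w)\neq0,\qquad\ell_\alpha^{n+1}w=0.
\end{equation}

Over $\BC$, the spin cover of $G_\Lambda$ is $\mathrm{SL}_2\times\mathrm{SL}_2$, with raising operators $e_\alpha$ and $e_{\alpha'}$. There are two possibilities over $\BQ$.

\medskip
\noindent{\bf Case 1: $\Lambda$ is isotropic over $\BQ$.} We take $\alpha,\alpha'$ rational. The two factors are then defined over $\BQ$. The second factor commutes with $e_\alpha$, and acts on the span of $\beta$ and $\alpha$ by the standard representation. Choose $\gamma\in\Gamma$ in this factor with $\gamma^{-1}\beta=a\beta+c\alpha$ and $c\neq0$. Choose $w_0\in K$ of nonzero rank, and put
\[
w=\gamma\,\ell_{\alpha'}^nw_0.
\]
Since $\gamma$ commutes with $\Gamma\cap\exp(\BQ e_\alpha)$, it commutes with $\ell_\alpha$ on $K$. Thus
\[
\ell_\alpha^{n+1}w=\gamma\,\ell_\alpha^{n+1}\ell_{\alpha'}^nw_0=0.
\]
Up to a nonzero factor, the rank of $w$ is the Mukai pairing of $\alpha'^n\,\bar v(w_0)$ with $(a\beta+c\alpha)^n\in\SH$. The latter class is a nonzero multiple of $\alpha^n\in H^{2n}(Y)$ plus terms of higher degree. So $\mathrm{rk}(w)$ is a nonzero multiple of $\mathrm{rk}(w_0)\int_Y\alpha^n\alpha'^n$, which is nonzero by the Fujiki relation.

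\medskip
\noindent{\bf Case 2: $\Lambda$ is anisotropic over $\BQ$.} The spin cover is $\mathrm{Res}_{F/\BQ}\mathrm{SL}_2$ for a real quadratic field $F$. Choose coordinates in which $\exp(e_\Lambda)$ is the upper unipotent subgroup and one of its $\Gamma$-conjugates is the lower one. A subgroup $\Gamma_1\subset\mathrm{SL}_2(\CO_F)$ of finite index acts on $K$. Its upper unipotent elements span a finite-dimensional subspace of $\mathrm{End}(K)$, because a subgroup of finite index among them acts by line bundles. The same holds for its lower unipotent elements.

By the theorem of Carter, Keller, and Paige \cite[Theorem 6.1]{Mo}, the elementary matrices in $\Gamma_1$ boundedly generate a subgroup $\Gamma_2$ of finite index. Hence $\Gamma_2$ spans a finite-dimensional subalgebra of $\mathrm{End}(K)$. By Serre \cite[Th\'eor\`eme 5]{S}, a finite-dimensional representation of $\Gamma_2$ agrees on a subgroup of finite index with an algebraic representation of $\mathrm{Res}_{F/\BQ}\mathrm{SL}_2$. We apply this to the regular representation of the subalgebra.

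It follows that $K$ is a direct sum of finite-dimensional irreducible representations of $\mathfrak{sl}_2\times\mathfrak{sl}_2$, with raising operators $\ell_\alpha$ and $\ell_{\alpha'}$. As a module over these two operators, each summand is cyclic of the form
\[
\BC[x,y]/(x^{a+1},y^{b+1}).
\]
The generator $w$ of some summand has nonzero rank. For this summand, $\alpha^{a+1}=\alpha'^{b+1}=0$ in $\CH^*(Y)_\BC$. As $\alpha^n$ and $\alpha'^n$ are nonzero in cohomology, we get $a,b\geq n$. On the other hand $\ell_\alpha^a\ell_{\alpha'}^bw\neq0$, so $a+b\leq2n$. Hence $a=b=n$, which gives \eqref{goal}.
\end{proof}

\section{The weak splitting property}

In this section we prove Theorems \ref{crit} and \ref{main}. Proposition \ref{large} only concerns general fibers, and a given $\Lambda$-family might avoid them. We first show how to reach every such family by monodromy.

\subsection{A lattice lemma}
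Fix a connected component of the moduli space of marked orbifolds, with lattice $L$ of rank at least $6$ and monodromy group $\Mon$. We view periods as oriented positive planes in $L_\BR$.

\begin{lem}\label{lattice}
Let $h\in L$ be a positive vector, and let $\CU$ be a nonempty open set of periods orthogonal to $h$. Let $\Lambda\subset L_\BQ$ be a plane of signature $(1,1)$, and let $\CC\subset\Lambda_\BR$ be a nonempty open cone of positive vectors. Then there exist $g\in\Mon$ and $p\in\CU$ such that $p$ is orthogonal to $g\Lambda$, and the orthogonal projection of $h$ to $g\Lambda$ lies in $g\CC$.
\end{lem}

\begin{proof}
For $e$ isotropic and $a\in e^\perp$, consider the Eichler transvections
\[
E_m(x)=x+m(x,a)e-m(x,e)a-\tfrac12m^2q(a)(x,e)e.
\]
If $e$ and $a$ are rational, then $E_m\in\Mon$ for all sufficiently divisible $m$, by (P1). By Meyer's theorem, the rational pairs $(e,a)$ are dense among the real ones.

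Choose $p_0\in\CU$ and a real isotropic vector $e\in p_0^\perp$ with $(e,h)>0$. We may assume that the projection of $e$ to $\Lambda$ lies in $\CC$. Indeed, take a rational isotropic $e'$ with this property and with $(e,e')\neq0$. Take a rational $a'\in e'^\perp$ with $q(a')(e,e')<0$. The transvections attached to $(e',a')$ move the ray of $e$ arbitrarily close to the ray of $e'$. We replace $(\Lambda,\CC)$ by its inverse image under one of them.

Choose a basis $\lambda_1,\lambda_2$ of $\Lambda_\BR$ with $(\lambda_1,e)=1$ and $(\lambda_2,e)=0$. Then $q(\lambda_2)<0$. Choose $\mu\in p_0^\perp\cap e^\perp$ with $q(\mu)=q(\lambda_2)$ and $(\mu,\lambda_2)\geq0$. The vector $a=\lambda_2-\mu$ has $q(a)<0$, and the reflection $s_a$ sends $\lambda_2$ to $\mu$. A direct computation gives
\begin{align*}
E_m\lambda_1\wedge E_m\lambda_2&=-\tfrac12m^2q(a)\,e\wedge s_a(\lambda_2)+O(m),\\
(E_mx,h)&=-\tfrac12m^2q(a)(e,h)\,(x,e)+O(m).
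\end{align*}
By the first formula, $E_m\Lambda_\BR+\BR h$ converges to the $3$-dimensional space spanned by $e$, $s_a(\lambda_2)$, and $h$, which is orthogonal to $p_0$. So $E_m\Lambda$ is orthogonal to a point of $\CU$ for large $m$. By the second formula, the projection of $h$ to $E_m\Lambda$ lies in $E_m\CC$ for large $m$. Both conclusions persist when $(e,a)$ is replaced by a nearby rational pair.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}\label{seccrit}
Let $Y$ be a projective member of the deformation class. We may assume that its Picard number is at least $2$. By \cite[Corollary 2.3]{B}, the weak splitting property is equivalent to
\begin{equation}\label{iso}
\alpha^{n+1}=0\in\CH^*(Y)_\BC\quad\text{for all isotropic }\alpha\in\NS(Y)_\BC.
\end{equation}
This equivalence only uses the Fujiki relation: the quotient of $\mathrm{Sym}^*\NS(Y)_\BC$ by these powers is Gorenstein with socle in degree $2n$, and the socle survives in cohomology.

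The rational planes containing an ample class are Zariski dense in the Grassmannian of planes in $\NS(Y)_\BC$. So it suffices to prove \eqref{iso} for $\alpha\in\Lambda_\BC$, where $\Lambda$ is one such plane. Mark $Y$, and choose an open convex cone $\CC\subset\Lambda_\BR$ of ample classes which meets no $z^\perp$ with $z\in\Lambda$ short. All markings below are taken in the same component.

\medskip
\noindent{\bf Step 1.} Let $Y_1$ be the member given by the assumption, with an ample class $h$. Apply Proposition \ref{large} with $W=\BQ h$. We obtain an open set $\CU$ of periods orthogonal to $h$, represented by orbifolds on which $h$ is ample and which have an autoequivalence of nonzero rank.

Apply Lemma \ref{lattice} and change the marking by $g^{-1}$. We find such an orbifold $Y_2$, with $\Lambda\subset\NS(Y_2)_\BQ$ and with an ample class $h_2$ whose projection to $\Lambda$ lies in $\CC$. Rational periods are dense among those orthogonal to $\Lambda$ and $h_2$. We may thus assume that $Y_2$ has Picard number $b_2-2\geq4$.

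\medskip
\noindent{\bf Step 2.} The segment from $h_2$ to its projection lies in the positive cone of $Y_2$. A small compact neighborhood of it meets $z^\perp$ for only finitely many short $z\in\NS(Y_2)$. Since $\NS(Y_2)_\BQ/\Lambda$ has dimension at least $2$, there is a rational ample class $h_3\notin\Lambda$ close to $h_2$ such that
\[
W=\Lambda+\BQ h_3
\]
contains none of these classes $z$, except those lying in $\Lambda$. Let $\lambda\in\CC$ be the projection of $h_3$.

Let $Y_3$ be a very general fiber near $Y_2$ of a $W$-family. Then $\NS(Y_3)_\BQ=W$ and $h_3$ is ample. By Proposition \ref{large}, $Y_3$ has an autoequivalence of nonzero rank. For a short $z\in\Lambda$, the function $(z,-)$ is constant and nonzero on the segment from $h_3$ to $\lambda$. No other short class of $W$ is orthogonal to a point of this segment, by the choice of $W$. By (P2), the class $\lambda$ is ample on $Y_3$.

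\medskip
\noindent{\bf Step 3.} Take $\Lambda$-families through $Y_3$ and through $Y$, both polarized by $\lambda$. By Propositions \ref{large} and \ref{relation}, the relation $\alpha^{n+1}=0$ holds on the general fiber of the first family.

The component of the marked moduli space and the class $\lambda$ determine a connected component of the domain of periods orthogonal to $\Lambda$. Both families map to its quotient by the pointwise stabilizer of $\Lambda$ in $\Mon$. The two period maps are algebraic by Borel's theorem, and dominant by the local Torelli theorem. By (P1), a general fiber of the second family is isomorphic to a general fiber of the first, compatibly with $\Lambda$. Hence $\alpha^{n+1}=0$ on the general fiber of the second family. It holds on $Y$ by specialization of cycles. \qed

\subsection{Proof of Theorem \ref{main}}\label{secquot}
We first describe $Y_0$. For $x\in X$, the stabilizer $G_x$ is abelian and acts diagonally on $V=T_xX$. Let $N_x\subset G_x$ be the subgroup generated by the elements whose fixed space has codimension $2$. It is a product of cyclic groups, acting on distinct planes in a symplectic splitting of $V$. Let $\widetilde V\to V/N_x$ be the product of the minimal resolutions. The varieties $\widetilde V/(G_x/N_x)$ glue to a projective crepant modification $Y_0\to X/G$. It resolves the singularities of codimension $2$, and has quotient singularities in codimension at least $4$; see \cite{BGMM}.

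Let $G'\subset G$ be generated by all the $N_x$, and let $Y_0'$ be the terminalization of $X/G'$. Then $Y_0'\to Y_0$ is finite and \'etale in codimension $1$, and $Y_0'$ is an irreducible symplectic orbifold \cite{BGMM}. This cover extends over locally trivial deformations. The Fujiki relation and \eqref{iso} descend along it. We may therefore assume that $G=G'$, and we verify the assumptions of Theorem \ref{crit}.

The $G$-invariant part of the second cohomology of the surface has rank at least $4$. For a $K3$ surface this follows from Nikulin's classification \cite{N}. For an abelian surface it holds because the linear part of $G$ is cyclic. After an equivariant deformation, the surface has two independent invariant divisor classes. Together with the Hilbert--Chow divisor, they show that $Y_0$ has Picard number at least $3$. If $G$ is trivial, then $b_2(Y_0)$ is $23$ or $7$. Otherwise $Y_0\to X/G$ has an exceptional divisor, and again $b_2(Y_0)\geq6$.

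Next, we have
\begin{equation}\label{mckay}
D^b(\CY_0)\simeq D^b([X/G]).
\end{equation}
The functor is pull-back followed by push-forward through the normalization of the main component of $\CY_0\times_{X/G}[X/G]$. Whether it is an equivalence can be checked \'etale locally on $X/G$; see \cite{CT}. Locally it is a product of the McKay equivalences for cyclic surface singularities \cite{KV}, made equivariant under $G_x/N_x$. This proves \eqref{mckay}.

By \cite{BKR,Ha}, the right-hand side of \eqref{mckay} is equivalent to
\[
D^b([S^n/(\mathfrak S_n\times G)])\qquad\text{or}\qquad D^b([B/(\mathfrak S_{n+1}\times G)]),
\]
where $B$ is the kernel of the sum map $A^{n+1}\to A$. All these equivalences are induced by isomorphisms over a dense open set, so they preserve ranks.

In the first case, the spherical twist along $\CO_S$ has a $G$-equivariant kernel of rank $-1$. Its $n$-th external power is equivariant under $\mathfrak S_n\times G$, and defines an autoequivalence of nonzero rank.

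In the second case, $\mathfrak S_{n+1}\times G$ acts on $B$ by affine maps. Choose an ample line bundle on the dual abelian variety which is linearized for the action of the linear parts. Its Fourier transform is a nonzero linearized vector bundle $E$ on $B$. Convolution with $E$ is an autoequivalence, since it is conjugate to tensoring with a line bundle. Its kernel is the pull-back of $E$ by the difference map $B\times B\to B$, which is equivariant for the affine action. We again obtain an autoequivalence of nonzero rank.

Theorem \ref{crit} now applies. \qed

\end{document}
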